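\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\hr}{\widehat\rho}
\newcommand{\hj}{\widehat\jmath}
\newcommand{\hb}{\widehat b}
\newcommand{\hu}{\widehat u}
\newcommand{\sr}{\mathsf r}
\newcommand{\sj}{\mathsf j}
\newcommand{\sbb}{\mathsf b}
\newcommand{\HS}{\mathrm{HS}}

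\title{Generalized hydrodynamics for the trapped Calogero fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ classical particles on the line with pair potential $1/(4\sinh^2(q/2))$, moving at positive density in an external potential that varies on scale $N$ and may depend on time. The dynamics has no noise, and the external potential breaks the conservation laws of the Calogero--Moser system. We start close to a smooth local generalized Gibbs ensemble, for instance from a local thermal equilibrium, with no smallness condition. We show that the equation of generalized hydrodynamics with a force term has a global classical solution, and that this solution describes the particles at all macroscopic times as $N\to\infty$. The law of the system stays within relative entropy $o(N)$ of an explicit time-dependent ensemble.
\end{abstract}

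\maketitle

\section{Introduction}

Integrable particle systems are among the few deterministic models whose large-scale motion can be derived from Newton's equations. The classical result is due to Boldrighini, Dobrushin and Sukhov~\cite{BDS}. It states that on the Euler scale the density $\rho(t,x,\la)$ of hard rods with position $x$ and velocity $\la$ solves $\partial_t\rho+\partial_x(v\rho)=0$, where the \emph{effective velocity} $v$ is determined by
\begin{equation}\label{veff}
v(\la)=\la+\int K(\la-\mu)\,\rho(\mu)\,\bigl(v(\la)-v(\mu)\bigr)\,\dd\mu
\end{equation}
and $K$ is the length of a rod. The theory of soliton gases~\cite{El} and \emph{generalized hydrodynamics} (GHD)~\cite{BCDF,CDY} predict the same equations for other integrable systems, with $K$ the two-body scattering shift. See~\cite{Spohn} for a review.

In experiments the particles are held in a trap. Doyon and Yoshimura~\cite{DY} proposed that a slowly varying force $F$ only adds an acceleration term:
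\begin{equation}\label{GHD}
\partial_t\rho+\partial_x(v\rho)+F\,\partial_\la\rho=0 .
\end{equation}
This is the form of GHD that was tested on cold atoms~\cite{SBDD}. The trap destroys the conservation laws behind~\eqref{veff}, and simulations of trapped hard rods show chaotic motion~\cite{CBM}. The conjecture is that~\eqref{GHD} nevertheless holds on the Euler scale.

We consider the \emph{hyperbolic Calogero fluid} in an external potential $U$. Its Hamiltonian at microscopic time $\tau$ is
\begin{equation}\label{ham}
\sum_{j=1}^N\frac{p_j^2}{2}+\sum_{j<k}\frac{1}{4\sinh^2((q_j-q_k)/2)}+\sum_{j=1}^NU\Bigl(\frac{\tau}{N},\frac{q_j}{N}\Bigr).
\end{equation}
For $U=0$ the system is integrable~\cite{CRM,Moser}, with scattering shift
\begin{equation}\label{K}
K(\la):=\log(1+\la^{-2}).
\end{equation}
Its generalized free energy and hydrodynamic equations were obtained at a physical level of rigor in~\cite[Chapter~11]{Spohn}. See also~\cite{BKMC} for the kinetic theory of Calogero models and~\cite{KKKS} for numerical tests of the thermodynamics.

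Without a force, the hydrodynamic limit is also known for the box-ball system~\cite{CS}. For the Toda lattice, Aggarwal proved an asymptotic scattering relation and identified the effective velocities in equilibrium~\cite{A1,A2}, and Aggarwal and Nicoletti recently proved the hydrodynamic limit~\cite{AN}. All these results concern exactly integrable dynamics. H\"ubner and Doyon~\cite{HD} proved global well-posedness of the force-free equation under a bound on the occupation function. For general pair potentials, Olla, Varadhan and Yau~\cite{OVY} derived the Euler equations up to the first shock, after adding noise and modifying the kinetic energy. We are not aware of a derivation of~\eqref{GHD} with a general force for particles with a smooth interaction, nor of a hydrodynamic limit for~\eqref{ham} even when $U=0$.

Our main results are Theorems~\ref{thm:pde} and~\ref{thm:main}. They state that~\eqref{GHD} has a global classical solution and that it is the hydrodynamic limit of~\eqref{ham}. Harmonic traps are allowed, and there is no restriction on the temperature, the density or the macroscopic time.

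The proof follows an idea of Lee, Schnelli, Stetler and Yau~\cite{LSSY}, who adapted Yau's relative entropy method~\cite{Yau} to Dyson Brownian motion started from a deformed Wigner matrix. They take the solution of the macroscopic equation and solve the equilibrium relation of a log-gas \emph{for the potential}. This gives a time-dependent reference ensemble. In the entropy production relative to that ensemble the terms of order zero and one cancel, and a quadratic remainder is left. We carry this out for~\eqref{ham} in three steps:
\begin{enumerate}
\item construct the time-dependent reference ensemble and compute its large deviations;
\item show that the entropy production is quadratic, and bound it by the entropy;
\item identify the currents.
\end{enumerate}

Section~\ref{sec:apriori} introduces the local densities and currents. A commutator identity gives a deterministic exclusion bound in the $(x,\la)$ plane, which later replaces the velocity cutoff of~\cite{OVY}. Step~(1) is done in Section~\ref{sec:ref}, where the equilibrium relation is the thermodynamic Bethe ansatz (TBA) equation. Step~(2) is done in Section~\ref{sec:entropy}.

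Step~(3), in Section~\ref{sec:currents}, is the point at which the relative entropy method usually needs noise or an ergodic hypothesis. Here it is deterministic. We prove a scattering relation for an arbitrary isolated cluster of particles by means of a monotone coupling of determinantal measures. No localization of eigenvectors or separation of eigenvalues is needed. The relation is used only on microscopic time intervals, on which the trap is negligible, and compensated compactness carries it to the macroscopic scale.

Section~\ref{sec:proofs} combines the three steps. The Appendix treats the macroscopic equation and the thermal initial states.

\section{Assumptions and main results}

\subsection{Definition of the model}
The phase space is $\mathcal W_N\times\R^N$, where $\mathcal W_N:=\{q_1<\dots<q_N\}$. The macroscopic variables are $t=\tau/N$ and $x_j=q_j/N$. We write $q_{jk}:=q_j-q_k$, $z=(x,\la)$ and $\jb z:=(1+|z|^2)^{1/2}$.

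\begin{assumption}\label{ass:F}
The force $F:=-\partial_xU$ belongs to $C^2([0,\infty)\times\R)$, and $\partial_xF$, $\partial_x^2F$ are bounded on $[0,T]\times\R$ for every $T$.
\end{assumption}

The \emph{Lax matrix} is the Hermitian matrix with entries
\[
L_{jj}:=p_j,\qquad L_{jk}:=\frac{\ii}{2\sinh(q_{jk}/2)}\quad(j\ne k).
\]
The first two sums in~\eqref{ham} add up to $\frac12\Tr L^2$. The \emph{empirical measure} is the probability measure on $\R^2$ given by
\[
\varrho^N(\varphi):=\frac1N\sum_{j=1}^N\varphi(x_j,L)_{jj}.
\]
Taking $\varphi=\chi(x)$, $\chi(x)\la$ and $\chi(x)\la^2/2$ gives the usual fields of mass, momentum and energy. We write $\varrho_t^N$ for the empirical measure at macroscopic time $t$.

\subsection{Hydrodynamic equation}
We parametrize states by an \emph{occupation function} $n=n(\la)\ge0$. Write $(1+Kn)\varphi:=\varphi+K*(n\varphi)$ and $K_1(\la):=\la K(\la)$. Convolutions always act in $\la$.

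\begin{lemma}\label{lem:dress}
Let $0\le n\in L^2\cap L^\infty(\R)$. Then $1+Kn$ is invertible on $L^2$, $L^\infty$ and $H^1$, with bounds depending only on $\|n\|_\infty$. Set
\begin{equation}\label{dress}
u:=(1+Kn)^{-1}1,\quad \rho:=nu,\quad w:=(1+Kn)^{-1}(K_1*\rho),\quad v:=\la+\frac wu,\quad j:=v\rho .
\end{equation}
Then $(1+2\pi\|n\|_\infty)^{-1}\le u\le1$. The map $n\mapsto(1-u,w)$ is smooth from $L^2$ to $H^1\times H^1$ near such $n$, with derivatives bounded in terms of $\|n\|_2+\|n\|_\infty$.
\end{lemma}

For rapidly decaying $n$ we have $K*(\la\rho)=\la\,K*\rho-K_1*\rho$. Hence
\begin{equation}\label{uv}
u=1-K*\rho,\qquad uv=\la-K*j,
\end{equation}
so that $v$ solves~\eqref{veff}.

\begin{assumption}\label{ass:V}
The function $V_0\in C^2(\R^2)$ satisfies $V_0\ge c|z|^2-C$, and $|\partial^\alpha V_0|\le C\jb z^2$ for $|\alpha|\le2$.
\end{assumption}

\begin{lemma}\label{lem:tba}
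There is a unique $0<n_0\le e^{-V_0}$ that solves the TBA equation $V_0=-\log n_0-K*n_0$. The function $K*n_0$ is $C^2$ and is bounded together with its derivatives up to order two. After adding a constant to $V_0$, the density $\rho_0$ given by~\eqref{dress} satisfies $\iint\rho_0=1$.
\end{lemma}

Both lemmas are proved in the Appendix. From now on $V_0$ is normalized in this way.

\subsection{Results on the hydrodynamic limit}

\begin{theorem}\label{thm:pde}
Under Assumptions~\ref{ass:F} and~\ref{ass:V}, there is a unique positive $n\in C^1([0,\infty)\times\R^2)$ that solves
\begin{equation}\label{transport}
\partial_tn+v\,\partial_xn+F\,\partial_\la n=0,\qquad n(0)=n_0,
\end{equation}
with $v$ as in~\eqref{dress}, and that satisfies on every interval $[0,T]$
\begin{equation}\label{nbounds}
n\le Ce^{-c|z|^2},\qquad |\partial_z^\alpha\log n|\le C\jb z^2\quad(|\alpha|\le2).
\end{equation}
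Second derivatives are understood weakly. The density $\rho=nu$ is a classical solution of~\eqref{GHD}.
\end{theorem}

With this solution we define the \emph{reference ensemble} on $\mathcal W_N\times\R^N$ by the density
\begin{equation}\label{psi}
\psi_t^N:=\frac1{Z_t^N}\exp\Bigl(-\sum_{j=1}^NV_t(x_j,L)_{jj}\Bigr),\qquad V_t:=-\log n(t)-K*n(t).
\end{equation}
Let $f_t^N$ be the density of the law of the system at macroscopic time $t$, and let $S(f|\psi):=\int f\log(f/\psi)$.

\begin{assumption}\label{ass:f}
We have $S(f_0^N|\psi_0^N)=o(N)$, and $\sup_N\E\,\varrho_0^N(|z|^p)<\infty$ for every $p\ge1$.
\end{assumption}

Here are two examples.
\begin{enumerate}
\item \emph{Local thermal equilibrium.} Let $V_0=\beta(x)(\la-v_0(x))^2/2+U_0(x)$ satisfy Assumption~\ref{ass:V}, with $\beta$, $1/\beta$ and $v_0$ bounded. Then $\psi_0^N$ is the usual local Gibbs state, and $f_0^N=\psi_0^N$ satisfies Assumption~\ref{ass:f} by Lemma~\ref{lem:thermal}. In particular, the fluid may be prepared in equilibrium in one trap and released into another.
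\item For every $V_0$ as in Assumption~\ref{ass:V}, one may take $\psi_0^N$ conditioned on $\varrho^N(e^{c|z|^2})\le C$, for suitable $c$ and $C$. See Remark~\ref{rem:example}.
\end{enumerate}

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{ass:F}, \ref{ass:V} and~\ref{ass:f} hold, and let $\rho$ be the solution in Theorem~\ref{thm:pde}. Then, for every $T>0$ and every continuous $\varphi$ of at most polynomial growth,
\begin{equation}\label{main1}
\lim_{N\to\infty}\E\sup_{t\le T}\Bigl|\varrho_t^N(\varphi)-\iint\varphi(x,\la)\rho(t,x,\la)\,\dd x\,\dd\la\Bigr|=0 .
\end{equation}
Moreover, for every $t\ge0$,
\begin{equation}\label{main2}
\lim_{N\to\infty}N^{-1}S(f_t^N|\psi_t^N)=0 .
\end{equation}
\end{theorem}

\begin{remark}
Statement~\eqref{main2} is propagation of local equilibrium in the sense of~\cite{Yau,OVY}. By the entropy inequality, events that are exponentially unlikely under $\psi_t^N$ have vanishing probability at time $t$. We obtain no rate of convergence. We also make no claim about microscopic times much longer than $N$, where the trap may thermalize the fluid.
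\end{remark}

\subsection{Notation and conventions}
We fix $T$. Constants $c,C>0$ may depend on $T$, $F$, $V_0$ and on fixed test functions, but not on the number of particles. We set $Q:=\operatorname{diag}(q_j)$ and $X:=Q/N$. The measures $\sigma_{jk}$ are defined by $\sigma_{jk}(g):=g(L)_{jk}$ and have total variation at most one. The norm of $C^{1/2}(\R)$ includes the supremum norm. For a function $g$ we introduce the antisymmetric kernel
\[
\kappa_g(\la,\mu):=\bigl(g(\la)-g(\mu)\bigr)K(\la-\mu),\qquad \kappa_g(\la,\la):=0,
\]
and we write $\jb{\kappa,\alpha\otimes\beta}:=\iint\kappa(\la,\mu)\,\alpha(\dd\la)\beta(\dd\mu)$. If $g\in C_c^\infty$, then $\kappa_g$ is continuous and vanishes at infinity. Multiplying~\eqref{veff} by $g\rho$ and integrating gives its weak form,
\begin{equation}\label{rate}
j(g)+\jb{\kappa_g,\rho\otimes j}=\rho(\la g).
\end{equation}

\section{Local conservation laws and a priori estimates}\label{sec:apriori}

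\subsection{Moment bounds}
By~\cite{CRM,Moser}, the equations of motion imply
\begin{equation}\label{lax}
\frac{\dd L}{\dd\tau}=[M,L]+\frac1NF(t,X),
\end{equation}
where $M$ is anti-Hermitian and $M_{jk}=\frac12\coth(q_{jk}/2)L_{jk}$ for $j\ne k$. The diagonal of $M$ plays no role below. The Schatten norms of even order $p$ therefore satisfy $\frac{\dd}{\dd t}\|L\|_p\le\|F(t,X)\|_p$ and $\frac{\dd}{\dd t}\|X\|_p\le\|L\|_p$. Gronwall's inequality gives, along every trajectory,
\begin{equation}\label{moments}
\sup_{t\le T}\varrho_t^N(\jb z^p)\le C_p\,\varrho_0^N(\jb z^p).
\end{equation}
In particular there are no collisions, and the flow is global.

We measure the local size of a configuration by
\[
E_k:=\sum_l e_{kl}\ge1,\qquad e_{kl}:=|L_{kl}|+e^{-|q_{kl}|/8}.
\]
Let $\nu_i$ be the number of particles in $[i,i+1)$.

\begin{lemma}\label{lem:E}
For every configuration of $m$ particles and every integer $p\ge1$,
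\begin{equation}\label{Ebound}
\sum_{i\in\mathbb Z}\nu_i^{p+1}+\sum_kE_k^p\le C_p\bigl(m+\Tr L^{2p}\bigr).
\end{equation}
Along the flow of~\eqref{ham}, as long as $\|F(t,X)\|\le N$, we have $\sum_k|\frac{\dd}{\dd\tau}E_k^p|\le C_p\sum_kE_k^{p+2}$.
\end{lemma}

\begin{proof}
If $q_k\in[i,i+1)$, then $\nu_i\le1+C(L^2)_{kk}$. Since $\sum_k((L^2)_{kk})^p\le\Tr L^{2p}$, this bounds the first sum. Next, $E_k\le(L^2)_{kk}+C\sum_le^{-|q_{kl}|/8}$. The $p$th powers of the last sum add up to at most $C\sum_i\nu_i^{p+1}$, by the inequalities of H\"older and Young. This proves~\eqref{Ebound}.

Since $|\coth(q_{kl}/2)|\le1+2|L_{kl}|$, the equations of motion give $|\frac{\dd}{\dd\tau}E_k|\le CE_k\sum_le_{kl}(E_k+E_l)$. The second claim follows from $E_k^pE_l\le E_k^{p+1}+E_l^{p+1}$ and $e_{kl}=e_{lk}$.
\end{proof}

\subsection{Densities and currents}
For $y\in\R$ consider the matrices
\[
\Pi:=(1+e^{y-Q})^{-1},\qquad\Omega:=\Pi(1-\Pi)=-\partial_y\Pi,\qquad J:=\tfrac12\bigl(\Pi L(1-\Pi)+(1-\Pi)L\Pi\bigr).
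\]
The first two are diagonal, and $\Omega_k(y)$ is the logistic probability density centered at $q_k$. We define the density $\sr_y$, the current $\sj_y$ and the collisional current $\sbb_y$, all measures in $\la$, by
\[
\sr_y(g):=\Tr\Omega g(L),\qquad\sj_y(g):=\Tr Jg(L),\qquad\sbb_y:=\sj_y-\la\,\sr_y .
\]

\begin{lemma}\label{lem:pauli}
For every configuration, every $y$ and every interval $I$,
\begin{equation}\label{pauli}
\sr_y(I)\le\tfrac14+\tfrac12|I|,\qquad|\sbb_y|(1)\le2\,\sr_y(1),\qquad|\sbb_y|(\la^2)\le C\,\sr_y(\jb\la^2).
\end{equation}
Every positive measure $\sr$ that obeys the first bound satisfies, for $k\ge0$,
\begin{equation}\label{product}
\sr(1)\,\sr(\jb\la^k)\le C\,\sr(\jb\la^{k+1}).
\end{equation}
\end{lemma}

\begin{proof}
The left side of~\eqref{product} is at most $2\iint_{|\mu|\le|\la|}\jb\la^k\,\sr(\dd\mu)\sr(\dd\la)$, and~\eqref{product} follows.

Let $\zeta$ be the vector with entries $\Omega_k^{1/2}$. Since $\Pi_j(1-\Pi_k)=\zeta_j\zeta_ke^{q_{jk}/2}$, we have
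\begin{equation}\label{comm}
[\Pi,L]=\ii\Gamma,\qquad\Gamma:=\zeta\zeta^*-\Omega .
\end{equation}
We use the indices $a,b$ for an orthonormal eigenbasis of $L$. The commutator has zero diagonal in this basis, so $|\zeta_a|^2=\Omega_{aa}$. As $\Omega\ge0$, it follows that $|\Gamma_{ab}|^2\le4\Omega_{aa}\Omega_{bb}$.

Let $\xi:=\mathbf 1_I(L)\zeta$, so that $\|\xi\|^2=\jb{\zeta,\xi}=\sr_y(I)$, and let $\la_0$ be the midpoint of $I$. Since $\Omega\le1/4$,
\[
\sr_y(I)^2-\tfrac14\sr_y(I)\le\jb{\xi,\Gamma\xi}\le\bigl|\jb{\xi,[\Pi-\tfrac12,L-\la_0]\xi}\bigr|\le\tfrac12|I|\,\sr_y(I).
\]
This is the first bound. By~\eqref{comm}, $\Pi L(1-\Pi)=L\Omega+\ii\Gamma(1-\Pi)$. Hence $\sbb_y=\sum_a\operatorname{Im}(\Gamma\Pi)_{aa}\,\delta_{\la_a}$, and $|\sbb_y|(1)\le\|\Gamma\|_1\le2\sr_y(1)$. Finally, $L\Gamma\Pi L=L\Gamma L\Pi+\ii L\Gamma^2$ gives
\[
|\sbb_y|(\la^2)\le\|L\Gamma L\|_1+\sum_a|\la_a|(\Gamma^2)_{aa}\le2\sr_y(\la^2)+4\sr_y(|\la|)\,\sr_y(1).
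\]
We conclude with~\eqref{product}.
\end{proof}

Along the flow we set $\rho^N(t,x):=\sr_{Nx}$ and $j^N(t,x):=\sj_{Nx}$.

\begin{lemma}\label{lem:balance}
For $g\in C_c^\infty(\R)$ we have
\begin{equation}\label{balance}
\partial_t\rho^N(g)+\partial_xj^N(g)=\sum_k\Omega_k(Nx)\bigl(F(t,x_k)\,g'(L)_{kk}+\epsilon_k(t)\bigr),\qquad\sum_k|\epsilon_k(t)|^2\le C .
\end{equation}
\end{lemma}

\begin{proof}
The identity $(\Pi_j-\Pi_k)\coth(q_{jk}/2)=\Pi_j(1-\Pi_k)+\Pi_k(1-\Pi_j)$ shows that $\partial_\tau\Pi+[\Pi,M]=J$. By~\eqref{lax},
\begin{equation}\label{height}
\partial_\tau\Tr\Pi g(L)=\sj_y(g)+N^{-1}\Tr\Pi B,
\end{equation}
where $B$ is the derivative of $g(L)$ in the direction $F=F(t,X)$. In the eigenbasis, $B_{ab}$ is $F_{ab}$ times the divided difference of $g$ at $\la_a,\la_b$. Hence $\|B-Fg'(L)\|_{\HS}\le C\|[F,L]\|_{\HS}$. The last norm is bounded, because $|[F,L]_{jk}|\le CN^{-1}|q_{jk}L_{jk}|\le CN^{-1}$. Now differentiate~\eqref{height} in $y$.
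\end{proof}

\subsection{Limit points}

\begin{definition}\label{def:weak}
A \emph{weak solution} is a weakly continuous path $(\hr_t)_{t\le T}$ of probability measures on $\R^2$, with each moment bounded in $t$, that has the following properties. It disintegrates as $\hr(t,x,\dd\la)\,\dd x$, and there are signed measures $\hj(t,x)=\la\hr(t,x)+\hb(t,x)$ such that:
\begin{enumerate}
\item for almost all $(t,x)$, the pair $(\hr,\hb)$ obeys the bounds~\eqref{pauli};
\item $\partial_t\hr+\partial_x\hj+F\partial_\la\hr=0$ in the sense of distributions;
\item for almost all $(t,x)$, the pair $(\hr,\hj)$ obeys~\eqref{rate} for all $g\in C_c^\infty(\R)$.
\end{enumerate}
\end{definition}

The next result involves no probability. It is proved in Section~\ref{sec:currents}.

\begin{theorem}\label{thm:limit}
Consider a sequence of initial configurations with $N\to\infty$ and $\sup_N\varrho_0^N(|z|^p)<\infty$ for every $p$. Then the paths $(\varrho_t^N)_{t\le T}$ are relatively compact in $C([0,T];\mathcal P(\R^2))$, and every limit point is a weak solution.
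\end{theorem}

\section{Reference ensemble}\label{sec:ref}

\subsection{Action-angle variables and known results}
We use the following theorem for a system of $m$ particles. We abbreviate $K_{ab}:=K(\la_a-\la_b)$ for $a\neq b$.

\begin{theorem}[Ruijsenaars~\cite{Ruij}]\label{thm:R}
The matrix $L$ has simple eigenvalues $\la_1<\dots<\la_m$. There are functions $\theta_1,\dots,\theta_m$ such that $(q,p)\mapsto(\la,\theta)$ is a volume-preserving diffeomorphism of $\mathcal W_m\times\R^m$ onto itself, with the following properties. For $U=0$, the $\la_a$ are conserved and $\dd\theta_a/\dd\tau=\la_a$. The matrix $A$ that represents $e^Q$ in the eigenbasis of $L$ has principal minors
\begin{equation}\label{minors}
\det A_S=\exp\Bigl(\sum_{a\in S}\theta_a+\frac12\sum_{a\in S,\,b\notin S}K_{ab}\Bigr).
\end{equation}
\end{theorem}

By~\eqref{minors} and Cramer's rule,
\begin{equation}\label{diagA}
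(A^{\pm1})_{aa}=\exp\Bigl(\pm\theta_a+\frac12\sum_{b\ne a}K_{ab}\Bigr).
\end{equation}
Thus, if all particles lie in an interval of length $\ell$ centered at $y_0$, then
\begin{equation}\label{window}
2|\theta_a-y_0|\le\ell-\sum_{b\ne a}K_{ab}.
\end{equation}
Formula~\eqref{diagA} is the basis of Spohn's computation of the free energy~\cite{Spohn}. The next proposition is a rigorous and inhomogeneous version of that computation. For large deviations of the Toda chain, see~\cite{GM,GGKL}.

\subsection{Free energy and large deviations}
Let $\hr$ be a probability density on $\R^2$ with finite second moment, such that $\hu:=1-K*\hr\ge0$. We set
\begin{equation}\label{defh}
\mathcal E(\hr):=\iint\hr\Bigl(\log\frac\hr\hu-1\Bigr),\qquad
\mathcal H_t(\hr):=\int h\,\dd x,\qquad
h:=\int\Bigl(\hr\log\frac{\hr}{n\hu}-\hr+n\hu\Bigr)\dd\la\ge0,
\end{equation}
where $n=n(t)$. For all other probability measures both functionals are $+\infty$. The definition of $V_t$ gives
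\begin{equation}\label{HE}
\mathcal H_t(\hr)=\mathcal E(\hr)+\hr(V_t)+\iint n(t),\qquad\mathcal H_t(\rho_t)=0 .
\end{equation}

\begin{proposition}\label{prop:LD}
Fix $t$. Then $N^{-1}\log Z_t^N\to\iint n(t)$. Moreover, if $f^N$ are densities under which $\varrho^N$ converges in law to a random measure $\hr$, then
\begin{equation}\label{lsc}
\E\,\mathcal H_t(\hr)\le\liminf_{N\to\infty}N^{-1}S(f^N|\psi_t^N).
\end{equation}
The same holds along subsequences.
\end{proposition}

\begin{proof}
We drop $t$. Let $\mathcal P_D$ be the compact set of probability measures with second moment at most $D$. For a bounded interval $I$, let $L_I$ be the Lax matrix of the particles with $x_j\in I$, and let $\ell:=N|I|$.

\emph{Step 1: cutting.} Suppose that $\varrho^N\to\hr$ within $\mathcal P_D$. By~\eqref{Ebound} with $p=1$, an interval of microscopic length $r\ge1$ contains at most $C\sqrt{rN}$ particles. So the $x$-marginal of $\hr$ has no atoms. Moreover, the entries of $L$ that link $I$ to its complement form a matrix of rank $O(N^{3/4})$ plus a matrix of norm $o(1)$. The first matrix comes from the particles within distance $\sqrt N$ of an endpoint. We apply the resolvent identity, and use that linear combinations of the functions $(\la-\omega)^{-1}$, $\omega\notin\R$, are dense in $C_0(\R)$. This shows that the eigenvalues of $L_I$ satisfy
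\begin{equation}\label{cut}
\ell^{-1}\sum_a\delta_{\la_a}\longrightarrow\hr_I:=|I|^{-1}\hr(I\times\cdot\,)\qquad\text{weakly}.
\end{equation}
By~\eqref{window} and lower semicontinuity, $K*\hr_I\le1$ on the support of $\hr_I$. The bound extends to $\R$, because $K$ is even, and convex and decreasing on $(0,\infty)$. As $I$ is arbitrary, $\hu=1-K*\hr$ is a function with values in $[0,1]$.

\emph{Step 2: upper bound on volumes.} We claim that for every $\hr\in\mathcal P_D$ and $s<\mathcal E(\hr)$ there is a neighborhood $\mathcal O$ of $\hr$ such that, for large $N$,
\begin{equation}\label{vol}
\operatorname{Vol}\{\varrho^N\in\mathcal O\cap\mathcal P_D\}\le e^{-Ns}.
\end{equation}
We may assume that $\hr$ is a limit as in Step 1, since otherwise the set is empty for small $\mathcal O$ and large $N$. Let $\varphi$ be continuous and constant outside a compact set, and let $\varphi_\eps:=\varphi-\eps|z|^2$. Divide $\R$ into cells $I$ of length $\delta$, and let $x_I$ be the point of $\bar I$ closest to the origin. For a large finite family of cells set $u_I:=1+\eta-\min(K,\eta^{-1})*\hr_I$, and for the other cells set $u_I:=1$.

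By~\eqref{cut}, the following holds on the set in~\eqref{vol} if $\mathcal O$ is small and $N$ is large. In each cell the right side of~\eqref{window} is at most $\ell u_I(\la_a)$. Also, since $\sum_I\Tr L_I^2\le\Tr L^2$,
\[
\sum_I\Tr\varphi_\eps(x_I,L_I)\ge N\bigl(\hr(\varphi)-\eps D-o_\delta(1)\bigr).
\]
We pass to action-angle variables in each cell and sum over the numbers of particles. The volume is then at most
\[
e^{-N(\hr(\varphi)-\eps D-o_\delta(1))}\prod_I\sum_{m\ge0}\frac1{m!}\Bigl(\ell\int u_I(\la)\,e^{\varphi_\eps(x_I,\la)}\dd\la\Bigr)^m .
\]
Let $\delta,\eta\to0$ and let the finite family exhaust $\R$. The exponential rate tends to $\hr(\varphi)-\iint\hu\,e^{\varphi_\eps}-\eps D$. By the variational formula for the entropy relative to the finite measure $\hu\,e^{-\eps|z|^2}\dd z$, the supremum of this rate over $\varphi$ is at least $\mathcal E(\hr)-\eps D$. This proves~\eqref{vol}.

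\emph{Step 3: lower bound on $Z^N$.} Take the cells $I\subset[-B,B]$ and set $\rho_I(\la):=\alpha\rho(x_I,\la)\mathbf 1(|\la|\le B)$, where $\alpha$ is fixed by $\sum_I\delta\rho_I(1)=1$. Then $\alpha\to1$ as $\delta\to0$ and $B\to\infty$, and so $\tilde u_I:=1-K*\rho_I\ge c$. Choose integers $m_I=\ell\rho_I(1)+O(1)$ with sum $N$.

In the cell $I$, sample $m_I$ points $\la_a$ independently with density proportional to $\rho_I$. With probability tending to one, $\ell^{-1}\sum_a\delta_{\la_a}$ is within $o(1)$ of $\rho_I$, and
\[
\max_a\Bigl|\ell^{-1}\sum_{b\ne a}K_{ab}-K*\rho_I(\la_a)\Bigr|\le\eps .
\]
The last bound follows from a fourth moment estimate and a union bound. For such $\la$ we allow all angles with $2|\theta_a-y_I|\le\ell(\tilde u_I(\la_a)-3\eps)$, where $y_I$ is the midpoint of $NI$. By~\eqref{diagA}, $\Tr e^{\pm(Q-y_I)}\le m_Ie^{\ell(1-2\eps)/2}$. Hence the corresponding particles lie in $NI$, at distance at least $\eps\ell/2$ from its endpoints.

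We now put the cells together. The full Lax matrix is exponentially close to $\bigoplus_IL_I$, so $\varrho^N(V)=\sum_I\delta\rho_I(V(x_I,\cdot))+o_\delta(1)+o(1)$. By Theorem~\ref{thm:R} and Stirling's formula, these configurations have volume at least
\[
\exp\Bigl(N\sum_I\delta\int\rho_I\Bigl(1+\log\frac{\tilde u_I-3\eps}{\rho_I}\Bigr)\dd\la-o(N)\Bigr).
\]
Let $\eps,\delta\to0$ and then $B\to\infty$. We obtain $\liminf N^{-1}\log Z^N\ge-\mathcal E(\rho)-\rho(V)=\iint n$.

\emph{Step 4: conclusion.} Since $V\ge c|z|^2-C$ and $\Tr L^2\ge\sum_jp_j^2$, the integral of $e^{-N\varrho^N(V)}$ over $\{\varrho^N\notin\mathcal P_D\}$ is at most $e^{(C-cD)N}$. We cover $\mathcal P_D$ by finitely many neighborhoods as in~\eqref{vol}. The lower semicontinuity of $\hr\mapsto\hr(V)$, together with~\eqref{HE} and $\mathcal H\ge0$, gives the matching upper bound on $Z^N$.

The same estimates show that $\varrho^N$ is exponentially tight under $\psi^N$, and that
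\[
\mathcal I(\hr):=\sup_{\mathcal O\ni\hr}\ \liminf_{N\to\infty}\Bigl(-\frac1N\log\psi^N(\varrho^N\in\mathcal O)\Bigr)\ge\mathcal H(\hr).
\]
If $\Phi\le\mathcal I$ is bounded and continuous, a covering argument gives $\int e^{N\Phi(\varrho^N)}\psi^N\le e^{o(N)}$. The entropy inequality then yields $\E\Phi(\hr)\le\liminf N^{-1}S(f^N|\psi^N)$. The function $\mathcal I$ is nonnegative and lower semicontinuous, so it is an increasing limit of such $\Phi$. This proves~\eqref{lsc}. The last argument is standard; see~\cite{Mariani}.
\end{proof}

\begin{remark}\label{rem:example}
By~\eqref{nbounds}, the configurations in Step 3 satisfy $\varrho^N(e^{c|z|^2})\le C$ for large $N$, with $c,C$ independent of $\eps,\delta,B$. This event therefore has probability $e^{-o(N)}$ under $\psi_0^N$, which justifies the second example after Assumption~\ref{ass:f}.
\end{remark}

\subsection{Equation of motion of the potential}
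For fixed $(t,x)$ we introduce the operator
\[
\mathcal Tg(\mu):=g(\mu)+\int\kappa_g(\la,\mu)\rho(\la)\,\dd\la=(1+Kn)(ug)(\mu).
\]
It is the linearization of~\eqref{rate} in the current.

\begin{lemma}\label{lem:motion}
Let $\gamma:=-u^{-1}\partial_x\log n$. On $[0,T]$ we have $|\gamma|+|\partial_\la\gamma|\le C\jb z^2$ and
\begin{equation}\label{motion}
\partial_xV=\mathcal T\gamma,\qquad(\partial_t+F\partial_\la)V=-\la\gamma+\int\kappa_\gamma(\,\cdot\,,\mu)\,j(\mu)\,\dd\mu .
\end{equation}
The operator $\mathcal T^{-1}$ is bounded on $C^{1/2}(\R)$, uniformly in $(t,x)$. The quantity $\rho_t(V_t)+\iint n(t)$ does not depend on $t$.
\end{lemma}

\begin{pf}
\end{pf}
\begin{proof}
By~\eqref{nbounds} and Lemma~\ref{lem:dress}, applied to the translates of $n$, the functions $u^{-1}$ and $\partial_\la u$ are bounded. This gives the bound on $\gamma$.

For any first-order derivative $\partial$ we have $\partial V=-(1+Kn)\,\partial\log n$. This is the first identity. By~\eqref{transport} it also gives
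\[
(\partial_t+F\partial_\la)V=-(1+Kn)(uv\gamma)=-uv\gamma-K*(\gamma j),
\]
and the second identity follows from~\eqref{uv}.

If $\mathcal Tg=W$, then $\|ug\|_\infty\le C\|W\|_\infty$ by Lemma~\ref{lem:dress}, and $ug=W-K*(nug)$. Convolution with $K$ maps $L^2$ into $H^1\subset C^{1/2}$; see~\eqref{Khat}. This bounds $\mathcal T^{-1}$.

Finally, by~\eqref{HE} the last quantity equals $\iint\rho(1-\log n)$. It is constant because the flow of the vector field $(v,F)$ transports both the measure $\rho$ and the function $n$.
\end{proof}

\section{Evolution of the entropy}\label{sec:entropy}

Let $\hr$ be a weak solution. We write $\delta\rho:=\hr-\rho$, $\delta j:=\hj-j$ and $\delta b:=\hb-b$, where $b:=j-\la\rho=nw$. We will see in Section~\ref{sec:proofs} that $\E\,\delta\rho_t(V_t)$ is the limit of $N^{-1}S(f_t^N|\psi_t^N)$. The following estimate is the counterpart of~\cite[Proposition~5.3]{LSSY}. At the level of the macroscopic equation it is a weak-strong stability estimate in the spirit of~\cite{Daf}.

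\begin{proposition}\label{prop:entropy}
For every weak solution, every $t\le T$ and every $\Lambda\ge2$,
\begin{equation}\label{entropy}
\delta\rho_t(V_t)-\delta\rho_0(V_0)\le C\int_0^t\Bigl(\mathcal H_s(\hr_s)\log\Lambda+\frac{\hr_s(\jb z^3)}{\Lambda}\Bigr)\dd s .
\end{equation}
\end{proposition}

We first record what the local entropy $h$ in~\eqref{defh} controls. Fix $(t,x)$, and set $m_0:=\int\hr\,\dd\la$ and $m_2:=\int\jb z^2\hr\,\dd\la$.

\begin{lemma}\label{lem:pinsker}
We have $\int\jb z^2|\delta\rho|\,\dd\la\le C(\sqrt h+h)$, uniformly in $(t,x)$. In particular, $m_2\le C(1+h)$.
\end{lemma}

\begin{proof}
Let $d:=\hr-n\hu$, and let $\phi$ be the integrand of $h$. Then $\phi\ge(\sqrt{\hr}-\sqrt{n\hu})^2$ and $0\le\hu\le1$. Fix a large constant $B$. Where $\hr\le B\sqrt n$, we have $|d|\le Cn^{1/4}\sqrt\phi$. Where $\hr>B\sqrt n$, the bound~\eqref{nbounds} gives $\log(\hr/(n\hu))\ge1+c\jb z^2$, so that $\jb z^2|d|\le\jb z^2\hr\le C\phi$. Hence $\int\jb z^2|d|\le C(\sqrt h+h)$.

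Next, $d=\delta\rho+n\,K*\delta\rho$, and therefore $(1+Kn)(K*\delta\rho)=K*d$. By Lemma~\ref{lem:dress}, $\|K*\delta\rho\|_2\le C\|K\|_2\|d\|_1$. The claim follows from $\delta\rho=d-n\,K*\delta\rho$ and the decay of $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
\emph{Step 1: cancellation of the linear terms.} Property (1) of Definition~\ref{def:weak} gives $|\hj|(\jb z^2)\le C\hr(\jb z^3)$. Also $|V|+|\nabla_zV|\le C\jb z^2$ and $|\partial_tV|\le C\jb z^3$. After a cutoff and a mollification we may therefore test property (2) with $V$. Doing the same for $(\rho,j)$ and subtracting, we get
\begin{equation}\label{tested}
\delta\rho_t(V_t)-\delta\rho_0(V_0)=\int_0^t\!\!\int\Bigl[\delta\rho\bigl((\partial_s+F\partial_\la)V\bigr)+\delta j(\partial_xV)\Bigr]\dd x\,\dd s .
\end{equation}
By dominated convergence, property (3) extends to $g\in C^{1/2}(\R)$ and to $g=\gamma$. Subtracting~\eqref{rate} for the two solutions gives
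\[
\delta j(\mathcal T\gamma)+\jb{\kappa_\gamma,\delta\rho\otimes j}-\delta\rho(\la\gamma)=-\jb{\kappa_\gamma,\delta\rho\otimes\delta j}.
\]
By~\eqref{motion}, the left side is exactly the integrand in~\eqref{tested}. We insert $\delta j=\la\,\delta\rho+\delta b$ on the right and use the antisymmetry of $\kappa_\gamma$. The integrand is thus $\mathcal R_1-\mathcal R_2$, where
\[
\mathcal R_1:=\tfrac12\jb{(\la-\mu)\kappa_\gamma,\delta\rho\otimes\delta\rho},\qquad
\mathcal R_2:=\delta b(W),\qquad W(\mu):=\int\kappa_\gamma(\la,\mu)\,\delta\rho(\dd\la).
\]

Write $z=(x,\la)$ and $z'=(x,\mu)$. We have $K(r)\le r^{-2}$ and $K'(r)=-2/(r(1+r^2))$. The bounds on $\gamma$ in Lemma~\ref{lem:motion} then give
\begin{equation}\label{kernel}
|(\la-\mu)\kappa_\gamma|\le C\frac{\jb z^2+\jb{z'}^2}{\jb{\la-\mu}},\qquad
|\kappa_\gamma|\le C\Bigl(1+\frac{\jb{z'}^2}{\jb{\la-\mu}^2}\Bigr),\qquad
\|\kappa_\gamma(\la,\cdot)\|_{C^{1/2}}\le C\jb z^2 .
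\end{equation}
For the last bound, note that $|\partial_\mu\kappa_\gamma|\le C\jb z^2(1+\log_+|\la-\mu|^{-1})$. We may assume that $h<\infty$ for almost all $(s,x)$, since otherwise~\eqref{entropy} is trivial.

\emph{Step 2: the case $h\le1$.} Lemma~\ref{lem:pinsker} and~\eqref{kernel} give $|\mathcal R_1|\le Ch$ and $\|W\|_{C^{1/2}}\le C\sqrt h$. Let $g:=\mathcal T^{-1}W$. Then $\|g\|_{C^{1/2}}\le C\sqrt h$, and so $\jb{\la-\mu}|\kappa_g|\le C\sqrt h$. In terms of $b$, relation~\eqref{rate} reads
\[
b(g)+\jb{\kappa_g,\rho\otimes b}=\tfrac12\jb{(\la-\mu)\kappa_g,\rho\otimes\rho}.
\]
We subtract this from the same relation for $(\hr,\hb)$ and find
\[
\mathcal R_2=\delta b(\mathcal Tg)=-\jb{\kappa_g,\delta\rho\otimes\hb}+\tfrac12\jb{(\la-\mu)\kappa_g,\delta\rho\otimes(\hr+\rho)}.
\]
Since $|\hb|(1)\le2m_0\le C$ and $\|\delta\rho\|_1\le C\sqrt h$, we get $|\mathcal R_2|\le Ch$.

\emph{Step 3: the case $h>1$.} The measure $|\delta\rho|$ gives mass at most $C$ to each unit interval and has total mass at most $m_0+C$. Hence
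\[
\int\frac{|\delta\rho|(\dd\la)}{\jb{\la-\mu}}\le C\log(2+m_0),\qquad\int\frac{|\delta\rho|(\dd\la)}{\jb{\la-\mu}^2}\le C .
\]
By~\eqref{kernel}, $|\mathcal R_1|\le C(1+m_2)\log(2+m_0)$ and $|W(\mu)|\le C(\jb{z'}^2+m_0)$. By~\eqref{pauli} and~\eqref{product}, $|\mathcal R_2|\le C(1+m_2+m_0^2)\le C(1+m_2)$. We now use $1+m_2\le Ch$, the inequality $\log(2+m_0)\le2\log\Lambda+m_0/\Lambda$, and~\eqref{product} once more. This yields
\[
|\mathcal R_1|+|\mathcal R_2|\le Ch\log\Lambda+\frac C\Lambda\int\jb z^3\hr\,\dd\la .
\]
Integrating the bounds of Steps 2 and 3 proves~\eqref{entropy}.
\end{proof}

\section{Identification of the currents}\label{sec:currents}

In this section we prove Theorem~\ref{thm:limit}. Fix $g\in C_c^\infty(\R)$. For any configuration, the failure of~\eqref{rate} at the point $y$ is measured by
\[
\mathcal D(y):=\sj_y(g)+\jb{\kappa_g,\sr_y\otimes\sj_y}-\sr_y(\la g).
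\]
This quantity is not small. We show that its space-time averages are small, first for an isolated cluster and then for the trapped system.

\subsection{Scattering relation for isolated clusters}

\begin{lemma}\label{lem:cluster}
Consider $m$ particles that evolve with $U=0$, and suppose that $\|L\|\le R$, where $R\ge1$. Then, for every $\tau_0>0$,
\[
\Bigl|\int_0^{\tau_0}\!\!\int_\R\mathcal D(y)\,\dd y\,\dd\tau\Bigr|\le CRm^{3/2}.
\]
\end{lemma}

The proof rests on~\eqref{scatter} below, which is an analogue of the asymptotic scattering relation of~\cite{A1}. Reading positions off sums of principal minors goes back to Lax and Levermore~\cite{LL}.

\begin{proof}
Let $G_y(\varphi):=\Tr\Pi\varphi(L)$, and set
\[
\Theta:=\sum_ag(\la_a)\theta_a,\qquad\Theta':=\Tr Qg(L)+\frac12\int\jb{\kappa_g,\sr_y\otimes G_y}\,\dd y .
\]
By Theorem~\ref{thm:R}, $\partial_\tau\Theta=\Tr Lg(L)=\int\sr_y(\la g)\,\dd y$. We also have $\Tr Qg(L)=\int y\,\sr_y(g)\,\dd y$ and $\partial_yG_y=-\sr_y$, while $\partial_\tau G_y=\sj_y$ by~\eqref{height}. All these measures are supported on the fixed spectrum of $L$. An integration by parts and the antisymmetry of $\kappa_g$ give $\partial_\tau(\Theta'-\Theta)=\int\mathcal D\,\dd y$. It therefore suffices to prove the static estimate
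\begin{equation}\label{static}
|\Theta-\Theta'|\le CRm^{3/2}.
\end{equation}
Since $|L_{j,j+1}|\le R$, consecutive particles are at distance at least $c/R$.

Let $\Psi=(\Psi_{aj})$ be the unitary matrix with $A=\Psi e^Q\Psi^*$, and let $I_k$ be the set of the $k$ rightmost particles. Define a random $k$-element set $S_k$ of eigenvalue indices by
\[
\PP_k(S):=|\det\Psi_{S,I_k}|^2 .
\]
This is the determinantal measure of a $k$-dimensional subspace, and the subspaces increase with $k$. Determinantal measures of nested subspaces are stochastically ordered~\cite[Theorem~6.2]{Lyons}. By Strassen's theorem we can couple the sets so that $S_k=S_{k-1}\cup\{a_k\}$. Comparing one-point marginals shows that $\la_{a_k}$ has law $\sigma_{jj}$, where $j=m+1-k$.

Let $\xi_k:=\log\det A_{S_k}-\log\det A_{S_{k-1}}$. We claim that
\begin{equation}\label{scatter}
\theta_{a_k}=\xi_k+\frac12\sum_{l<k}K_{a_ka_l}-\frac12\sum_{l>k}K_{a_ka_l},\qquad\E|\xi_k-q_{m+1-k}|\le CR+2\log m .
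\end{equation}
The identity follows from~\eqref{minors}. For the estimate, write $q(I):=\sum_{j\in I}q_j$. The Cauchy--Binet formula gives $\det A_S=\sum_{|I|=k}e^{q(I)}|\det\Psi_{S,I}|^2$. Hence
\[
Y_k:=\log\det A_{S_k}-q(I_k)-\log\PP_k(S_k)\ge0 .
\]
The sets $I$ of size $k$ are indexed by partitions, which record the displacements of the labels from $I_k$. Therefore
\[
\E e^{Y_k}\le\sum_{|I|=k}e^{q(I)-q(I_k)}\le\prod_{i\ge1}\bigl(1-e^{-ci/R}\bigr)^{-1}\le e^{CR},
\]
and so $\E Y_k\le CR$. Moreover,
\[
\log\PP_k(S_k)-\log\PP_{k-1}(S_{k-1})=\log\PP(S_k\,|\,S_{k-1})-\log\PP(S_{k-1}\,|\,S_k).
\]
Each of the two conditional laws has at most $m$ atoms. So the absolute value of this difference has mean at most $2\log m$. This proves~\eqref{scatter}.

We multiply~\eqref{scatter} by $g(\la_{a_k})$, sum over $k$ and take expectations:
\begin{equation}\label{Theta}
\Theta=\Tr Qg(L)+\frac12\,\E\sum_k\sum_{b\in S_{k-1}}\kappa_g(\la_{a_k},\la_b)+O\bigl(m(R+\log m)\bigr).
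\end{equation}
Let $\mathcal N_k(\mu)$ be the number of $b\in S_{k-1}$ with $\la_b>\mu$, minus its mean. It vanishes for $|\mu|>R$. Its variance is at most $m$, because determinantal measures are negatively correlated. For every $\la$, the sum $\sum_{b\in S_{k-1}}\kappa_g(\la,\la_b)$ differs from its mean by $\int\partial_\mu\kappa_g(\la,\mu)\,\mathcal N_k(\mu)\,\dd\mu$. Since $\sup_\la\|\partial_\mu\kappa_g(\la,\cdot)\|_2\le C$, the supremum of this difference over $\la$ has mean at most $C\sqrt{mR}$. Hence the expectation in~\eqref{Theta} equals
\[
\sum_{i<j}\jb{\kappa_g,\sigma_{ii}\otimes\sigma_{jj}}+O(m^{3/2}R^{1/2}).
\]
Finally, $\int\Omega_i\Pi_j\,\dd y=\mathbf 1(i<j)+O(e^{-|q_{ij}|/2})$, and these errors add up to $O(mR)$. This proves~\eqref{static}.
\end{proof}

\subsection{Comparison with the trapped dynamics}

\begin{lemma}\label{lem:compare}
Under the assumptions of Theorem~\ref{thm:limit}, for every $\chi\in C_c^\infty((0,T)\times\R)$,
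\[
\lim_{N\to\infty}\iint\chi(t,x)\,\mathcal D(t,Nx)\,\dd x\,\dd t=0 .
\]
\end{lemma}

\begin{proof}
By~\eqref{moments} and~\eqref{Ebound}, we have $\sum_kE_k^p\le C_pN$ and $\|F(t,X)\|\le C\sqrt N$ on $[0,T]$.

\emph{Step 1: a sum over particles.} We have $|J_{kl}(y)|\le|L_{kl}|e^{-r}$, where $r$ is the distance from $y$ to the segment between $q_k$ and $q_l$. Also $|L_{kl}|\le CE_ke^{-|q_{kl}|/2}$. Thus $|J_{kl}(y)|\le CE_ke^{-(|q_{kl}|+|y-q_k|)/4}$. The coefficients $\alpha_{kl}:=\int J_{kl}\,\dd y$ and $\beta_{ikl}:=\int\Omega_iJ_{kl}\,\dd y$ therefore satisfy
\begin{equation}\label{ab}
|\alpha_{kl}|\le CE_ke^{-|q_{kl}|/4},\qquad|\beta_{ikl}|\le CE_ke^{-(|q_{kl}|+|q_{ki}|)/4}.
\end{equation}
We have $\int\mathcal D\,\dd y=\sum_kd_k$, where
\[
d_k:=\sum_l\alpha_{kl}\,g(L)_{lk}+\sum_{i,l}\beta_{ikl}\jb{\kappa_g,\sigma_{ii}\otimes\sigma_{lk}}-(Lg(L))_{kk},\qquad|d_k|\le CE_k^3 .
\]
The same ex\-po\-nen\-tial bounds show that
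\[
\int\chi(t,x)\,\mathcal D(t,Nx)\,\dd x=\frac1N\sum_k\chi(t,x_k)\,d_k+O(N^{-1}).
\]

\emph{Step 2: clusters.} Fix a large integer $m$, and set $R:=m^{1/100}$ and $\tau_0:=m^{3/4}$. We let $N\to\infty$ before $m\to\infty$, and we write $o_m(1)$ for quantities that vanish in this limit. Divide time into intervals of microscopic length $\tau_0$. We consider one such interval; all bounds are uniform in its position.

Divide the labels into consecutive clusters $\mathcal C$ of size $m$. At the start of the interval we copy each cluster, and we let the copy evolve in isolation with $U=0$. Primes refer to the copies. Thus $L'$ is block diagonal, and $\alpha'$, $\beta'$ vanish unless all indices lie in one cluster. Passing to diagonal blocks does not increase Schatten norms, and the isolated flow conserves them. Hence $\sum_k(E_k')^p\le C_pN$.

We call a cluster \emph{good} if it has $m$ elements and $E_k\le R$ for all $k\in\mathcal C$ throughout the interval. Lemma~\ref{lem:E} gives $\sum_k\sup_\tau E_k^p\le C_p\tau_0N$. Taking $p=200$, we see that the fraction of particles outside good clusters is at most $Cm\tau_0R^{-200}+m/N=o_m(1)$.

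The copy of a good cluster has $\|L'\|\le R$ by Schur's test. In both evolutions of a good cluster, neighboring particles are therefore at distance at least $c/R$. Let $\ell_k$ be the distance in labels from $k\in\mathcal C$ to $\mathbb Z\setminus\mathcal C$, and let $\Delta_k:=|q_k-q_k'|+|p_k-p_k'|$. The pair force has derivative at most $CR^4e^{-|q|}$ for $|q|\ge c/R$. Hence
\[
\frac{\dd\Delta_k}{\dd\tau}\le CR^4\sum_{l\in\mathcal C}e^{-c|k-l|/R}(\Delta_k+\Delta_l)+CR^3e^{-c\ell_k/(2R)}+CN^{-1/2}.
\]
The last two terms bound the forces from the other clusters and from the trap. We apply Gronwall's inequality to $\max_ke^{c\ell_k/(2R)}\Delta_k$. For $N$ large in terms of $m$, this maximum stays below $e^{CR^5\tau_0}$. So, for large $m$,
\begin{equation}\label{cone}
\Delta_k\le e^{-\tau_0}\qquad\text{if }\ell_k\ge R^7\tau_0 .
\end{equation}

\emph{Step 3: comparison of the $d_k$.} We claim that
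\begin{equation}\label{close}
\sum_{k,l}|L_{kl}-L_{kl}'|^2+\sum_{k,l}|\alpha_{kl}-\alpha_{kl}'|+\sum_{i,k,l}|\beta_{ikl}-\beta_{ikl}'|=o_m(1)N .
\end{equation}
Suppose first that $k$ lies in a good cluster and $\ell_k\ge2R^7\tau_0$. The terms whose other indices lie in the same cluster and satisfy~\eqref{cone} contribute $O(m^2R^2e^{-\tau_0})$. In each remaining term some particle is at distance at least $cR^6\tau_0$ from particle $k$. By~\eqref{ab} these terms contribute at most $Ce^{-\tau_0}(E_k+E_k')^3$. All other $k$ form a fraction $o_m(1)$ of the labels, and each contributes at most $C(E_k+E_k')^3$. The Cauchy--Schwarz inequality now gives~\eqref{close}.

Changing $\kappa_g$ by $\eps$ in the supremum norm changes $d_k$ by at most $C\eps E_k^3$, and similarly for $d_k'$. To compare $d_k$ with $d_k'$, we may therefore replace $\kappa_g$ by a finite sum of products of functions in $C_c^\infty$. For Lipschitz $\varphi$ we have $\|\varphi(L)-\varphi(L')\|_{\HS}\le\operatorname{Lip}(\varphi)\|L-L'\|_{\HS}$. By~\eqref{ab},
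\[
\sum_{k,l}\Bigl(|\alpha_{kl}|+\sum_i|\beta_{ikl}|\Bigr)^2+\sum_i\Bigl(\sum_{k,l}|\beta_{ikl}|\Bigr)^2\le C\sum_kE_k^6\le CN .
\]
These two bounds, \eqref{close} and the Cauchy--Schwarz inequality yield $\sum_k|d_k-d_k'|=o_m(1)N$.

\emph{Step 4: summation.} Let $\chi_{\mathcal C}$ be the value of $\chi$ at the first particle of $\mathcal C$ at the start of the interval. The particles are ordered and $\sum_k|p_k|\le CN$, so
\[
\sum_{\mathcal C}\sum_{k\in\mathcal C}|\chi(t,x_k)-\chi_{\mathcal C}|\le C(m+\tau_0).
\]
By Step 3 and the Cauchy--Schwarz inequality,
\[
\frac1N\sum_k\chi(t,x_k)\,d_k=\frac1N\sum_{\mathcal C\text{ good}}\chi_{\mathcal C}\sum_{k\in\mathcal C}d_k'+o_m(1).
\]
By Lemma~\ref{lem:cluster}, the average of the first term on the right over the time interval is $O(Rm^{1/2}/\tau_0)=o_m(1)$. Summing over the intervals completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:limit}}
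We use the div-curl lemma~\cite{Murat} in the following form. Suppose that $(r_i^N,s_i^N)\to(r_i,s_i)$ weakly in $L^2_{\mathrm{loc}}$ for $i=1,2$, and that $\partial_tr_i^N+\partial_xs_i^N$ is bounded in $L^2_{\mathrm{loc}}$. Then $r_1^Ns_2^N-r_2^Ns_1^N\to r_1s_2-r_2s_1$ in the sense of distributions. For stationary states this is known in physics as the factorization of $T\bar T$~\cite{Zam}.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By~\eqref{product} and~\eqref{moments}, $\rho^N(1)$ is bounded in $L^2(\dd x)$, uniformly in $t$. By~\eqref{pauli}, so are $\rho^N(g)$ and $j^N(g)$ for $g\in C_c^\infty$. The right side of~\eqref{balance} is at most $C\jb x\rho^N(1)+C$ in absolute value, so it is bounded in $L^2_{\mathrm{loc}}$.

The measure $\rho^N\dd x$ is a mollification of $\varrho_t^N$ on scale $1/N$. Hence~\eqref{balance} gives equicontinuity in time, and~\eqref{moments} gives tightness. This proves the compactness.

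Along a convergent subsequence we may assume that $j^N$ converges weakly as a measure on $[0,T]\times\R^2$. The bounds~\eqref{pauli} pass to the limit, which gives property (1) of Definition~\ref{def:weak}. When~\eqref{balance} is integrated against a test function, the terms $\epsilon_k$ contribute $O(N^{-1/2})$. This gives property (2).

By the div-curl lemma, $\jb{\kappa,\rho^N\otimes j^N}\to\jb{\kappa,\hr\otimes\hj}$ in distributions whenever $\kappa=\varphi_1\otimes\varphi_2-\varphi_2\otimes\varphi_1$ with $\varphi_1,\varphi_2\in C_c^\infty$. The kernel $\kappa_g$ is a uniform limit of finite sums of such kernels, and $\iint\rho^N(1)\,|j^N|(1)\le C$ by~\eqref{pauli} and~\eqref{product}. So the convergence holds for $\kappa=\kappa_g$ as well. Lemma~\ref{lem:compare} now gives~\eqref{rate} for $(\hr,\hj)$ almost everywhere. Letting $g$ range over a countable dense set proves property (3).
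\end{proof}

\section{Proof of the main result}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Assumption~\ref{ass:f}, the sequence of moments $(\varrho_0^N(|z|^p))_{p\in\mathbb N}$ is tight in $\R^{\mathbb N}$. The compactness bounds in the proof of Theorem~\ref{thm:limit} depend only on these moments, so the paths $(\varrho_t^N)_{t\le T}$ are tight as well. Take a subsequence along which paths and moments converge jointly in law. By Skorokhod's representation and Theorem~\ref{thm:limit}, the limiting path $\hr$ is almost surely a weak solution. By~\eqref{moments}, we have $\sup_{t\le T}\E\hr_t(\jb z^3)\le C$ and $\E\varrho_t^N(V_t)\to\E\hr_t(V_t)$.

At $t=0$, inequality~\eqref{lsc} gives $\mathcal H_0(\hr_0)=0$ almost surely. Hence $\hr_0=\rho_0$ by Lemma~\ref{lem:pinsker}. By Liouville's theorem, $\int f_t^N\log f_t^N$ is constant in time. Therefore
\[
\frac{S(f_t^N|\psi_t^N)-S(f_0^N|\psi_0^N)}N=\E\varrho_t^N(V_t)-\E\varrho_0^N(V_0)+\frac{\log Z_t^N-\log Z_0^N}N .
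\]
We let $N\to\infty$, using Proposition~\ref{prop:LD} and the last statement of Lemma~\ref{lem:motion}. This gives
\[
\mathcal S(t):=\lim_{N\to\infty}N^{-1}S(f_t^N|\psi_t^N)=\E\,\delta\rho_t(V_t).
\]
The function $\mathcal S$ is bounded, and $\E\mathcal H_t(\hr_t)\le\mathcal S(t)$ by~\eqref{lsc}. Proposition~\ref{prop:entropy} then yields
\[
\mathcal S(t)\le C\log\Lambda\int_0^t\mathcal S(s)\,\dd s+\frac C\Lambda\qquad(t\le T,\ \Lambda\ge2).
\]

Suppose that $\mathcal S=0$ on $[0,t_0]$, which is true for $t_0=0$. Gronwall's inequality gives $\mathcal S(t)\le C\Lambda^{C(t-t_0)-1}$ for $t\ge t_0$. Letting $\Lambda\to\infty$, we see that $\mathcal S=0$ up to time $t_0+1/(2C)$. After finitely many steps, $\mathcal S=0$ on $[0,T]$. By Lemma~\ref{lem:pinsker} and continuity in time, almost surely $\hr_t=\rho_t$ for all $t\le T$.

The subsequence was arbitrary. This proves~\eqref{main2}, as well as~\eqref{main1} for bounded $\varphi$. Test functions of polynomial growth are handled by truncation and~\eqref{moments}.
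\end{proof}

\appendix
\section*{Appendix}
\setcounter{section}{1}\setcounter{equation}{0}\setcounter{theorem}{0}

Here we prove Lemmas~\ref{lem:dress} and~\ref{lem:tba} and Theorem~\ref{thm:pde}, and we check the moment bounds for thermal states. The Fourier transform of $K$ is
\begin{equation}\label{Khat}
\widehat K(\xi)=2\pi\,\frac{1-e^{-|\xi|}}{|\xi|}>0 .
\end{equation}
It follows that convolution with $K$, and also with $K_1$, is bounded from $L^2$ to $H^1$.

\begin{proof}[Proof of Lemma~\ref{lem:dress}]
We have
\[
\frac{2\pi}{\widehat K(\xi)}-1=\frac{|\xi|}2+\frac\xi2\coth\frac\xi2-1=\frac{|\xi|}2+\sum_{k\ge1}\frac{2\xi^2}{\xi^2+4\pi^2k^2}.
\]
This is the characteristic exponent of a symmetric L\'evy process. Let $a:=\|n\|_\infty$. The multiplier $\widehat K/(1+a\widehat K)$ is $2\pi$ times the resolvent of this process at $1+2\pi a$. So it is the Fourier transform of a positive measure $K^{(a)}$ of mass $2\pi/(1+2\pi a)$.

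The equation $(1+Kn)\varphi=W$ is equivalent to
\[
\varphi=W-aK^{(a)}*W+K^{(a)}*\bigl((a-n)\varphi\bigr).
\]
The last term is a positive operator applied to $\varphi$, with norm at most $2\pi a/(1+2\pi a)<1$ on $L^2$ and on $L^\infty$. This gives invertibility on both spaces. Invertibility on $H^1$ follows from $\varphi=W-K*(n\varphi)$.

For $W=1$ the Neumann series has nonnegative terms, and the first one is $(1+2\pi a)^{-1}$. This is the lower bound on $u$, and then $u=1-K*(nu)\le1$. Finally, $n\mapsto Kn$ is a bounded linear map from $L^2$ into the operators on $H^1$, and $1-u=(1+Kn)^{-1}(K*n)$. The smoothness follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tba}]
Fix $x$. The map $n\mapsto e^{-V_0-K*n}$ is continuous and compact on the convex set $\{0\le n\le e^{-V_0}\}\subset L^2$. By Schauder's theorem it has a fixed point. Two solutions satisfy
\[
\int(n-n')\log(n/n')=-\int(n-n')\,K*(n-n')\le0,
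\]
so they coincide.

For $z=(x,\la)$, the function $\varphi_z:=K*n_0(x,\la+\cdot)\in H^1$ solves $\varphi=K*(e^{-V_0(x,\la+\cdot)}e^{-\varphi})$. The map $z\mapsto e^{-V_0(x,\la+\cdot)}\in L^2$ is $C^2$ and bounded, with bounded derivatives. The linearization of the equation is a translate of $1+Kn_0$. By Lemma~\ref{lem:dress} and the implicit function theorem, $z\mapsto\varphi_z$ is $C^2$ and bounded, with bounded derivatives. This gives the regularity of $K*n_0$.

Now replace $V_0$ by $V_0-\mu$. The mass $\iint\rho_0$ is continuous in $\mu$ and tends to zero as $\mu\to-\infty$. Differentiating the TBA equation gives $\partial_\mu n_0=\rho_0$. For large $\mu$ we have $n_0+K*n_0\ge\mu-V_0\ge\mu/2$ on a set of area $c\mu$, so that $\iint n_0\ge c\mu^2$. The mass is therefore unbounded, and it takes the value one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pde}]
Write $\tilde v:=v-\la=w/u$. The maps in Lemma~\ref{lem:dress} commute with translations in $\la$. We apply the chain rule to $z\mapsto n(x,\la+\cdot)\in L^2$ and use $H^1\subset L^\infty$. With $\|\cdot\|_*$ the norm of $L_x^\infty L_\la^2$, this gives
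\begin{equation}\label{tame}
\begin{gathered}
\|\tilde v[n]-\tilde v[n']\|_\infty\le C\|n-n'\|_*,\qquad\|\nabla\tilde v\|_\infty\le C\|\nabla n\|_*,\\
\|\nabla^2\tilde v\|_\infty\le C\bigl(\|\nabla^2n\|_*+\|\nabla n\|_*^2\bigr),
\end{gathered}
\end{equation}
where $C$ depends only on bounds for $\|\cdot\|_\infty$ and $\|\cdot\|_*$ of $n$ and $n'$.

\emph{Step 1: local existence and uniqueness.} Suppose that at some initial time $|\partial^\alpha n|\le Ce^{-c|z|^2}$ for $|\alpha|\le2$. Consider the continuous functions $\tilde v$ on a time interval of length $\eps$ with $\|\tilde v(t)\|_{W^{2,\infty}}\le B$. They form a complete space in the supremum norm. Given $\tilde v$, we transport the initial datum by the flow $\Xi_t$ of $(\la+\tilde v,F)$, and we compute a new $\tilde v$ from~\eqref{dress}.

If $\eps$ is small in terms of $B$, then $|\Xi_t^{-1}(z)-z|\le1+|z|/2$, and the first two derivatives of $\Xi_t^{-1}$ are bounded by $2$. By~\eqref{tame}, the new $\tilde v$ is then bounded in $W^{2,\infty}$ by a constant that depends only on the initial datum. We take this constant as $B$. The inverse flows of two fields differ by at most $C\eps$ times the distance between the fields. By~\eqref{tame}, the map is therefore a contraction for small $\eps$. Its fixed point gives the unique local solution $n=n_0\circ\Xi_t^{-1}$, which is $C^1$.

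\emph{Step 2: conservation form.} Let $r:=\partial_tu+\partial_x(uv)+F\partial_\la u$. By~\eqref{transport}, the left side of~\eqref{GHD} equals $nr$. Differentiating~\eqref{uv} then gives $(1+Kn)r=0$, so $r=0$. This proves~\eqref{GHD}. It also shows that $\dot u=-u\,\partial_xv$ along the flow. Hence $\det\nabla\Xi_t=u(0,\cdot)/u(t,\Xi_t)$. Since $\|n\|_\infty$ is conserved, both $u$ and this determinant are bounded above and below.

\emph{Step 3: global bounds.} We work on the part of $[0,T]$ where the solution exists. Let $\vartheta(t):=\int_0^t\|\tilde v\|_\infty$. Then $|\Xi_t^{\pm1}(z)|\le C(1+|z|+\vartheta)$, and so $\|n\|_*\le C\sqrt{1+\vartheta}$. By Lemma~\ref{lem:dress}, $\|\tilde v\|_\infty\le C\|n\|_*$, with $C$ depending only on $\|n\|_\infty$. Thus $\vartheta'\le C\sqrt{1+\vartheta}$. It follows that $\tilde v$ is bounded and that $\jb{\Xi_t(z)}$ is comparable to $\jb z$.

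Let $G(t):=2+\sup_{s\le t}\|\nabla\Xi_s\|_\infty$. By Step 2, $\|\nabla\Xi_t^{-1}\|_\infty\le CG$. So the bounded functions $\varphi=nu$ and $\varphi=nw$ satisfy $\|\varphi\|_{C^{1/2}}\le CG$ in $\la$. The kernel $K'(s)=-2/(s(1+s^2))$ is odd. Splitting the principal value integral at $|s|=G^{-2}$, we find $\|\partial_\la K*\varphi\|_\infty\le C\log G$. Since $K_1'\in L^2$, it follows that $\|\partial_\la v\|_\infty\le C\log G$.

A tangent vector $(\delta x,\delta\la)$ of the flow satisfies, by Step 2,
\[
\frac{\dd}{\dd t}(u\,\delta x)=u\,\partial_\la v\;\delta\la,\qquad\frac{\dd}{\dd t}\delta\la=\partial_xF\;\delta x .
\]
The derivative $\partial_xv$ has dropped out of this system. Hence $\log G(t)\le C+C\int_0^t\log G$, and $G$ is bounded. This is the logarithmic argument of Beale, Kato and Majda~\cite{BKM}.

Now~\eqref{tame} shows that $\nabla\tilde v$ is bounded and that $\|\nabla^2\tilde v\|_\infty\le C(1+\|\nabla^2\Xi_t\|_\infty)$. Gronwall's inequality then bounds $\nabla^2\Xi_t$, and hence $\nabla^2\Xi_t^{-1}$. By Lemma~\ref{lem:tba}, $n_0$ satisfies~\eqref{nbounds}, and therefore so does $n=n_0\circ\Xi_t^{-1}$. We can thus iterate Step 1 with a fixed step size up to time $T$.
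\end{proof}

\begin{lemma}\label{lem:thermal}
In the first example after Assumption~\ref{ass:f}, we have $\sup_N\int\varrho^N(|z|^p)\,\psi_0^N<\infty$ for every $p$.
\end{lemma}

\begin{proof}
We label the particles in a uniformly random order. Given the positions, the momenta are Gaussian with bounded means and variances.

Condition on all positions except $q_j$. The points of $[-2N,2N]$ at distance at least one from the other particles form a set of measure at least $2N$. The integral of $\sum_{k\ne j}|L_{jk}|^2$ over $q_j$ in this set is at most $CN$. By Jensen's inequality, the conditional normalization is at least $cN$. So the conditional density of $q_j$ is at most
\[
\frac CN\exp\Bigl(-cx_j^2-c\sum_{k\ne j}|L_{jk}|^2\Bigr).
\]
Hence $x_j$ and $\sum_{k\neq j}|L_{jk}|^2$ have bounded moments of all orders. Successive conditioning also gives $\E\exp(\sum_{k\neq j}e^{-|q_{jk}|/2})\le(1+C/N)^N$.

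It follows that $D_j:=\sum_k|L_{jk}|$ has bounded moments. Since $\pm L\le\operatorname{diag}(D_j)$, we have $\Tr|L|^p\le2\sum_jD_j^p$. This proves the lemma.
\end{proof}

\end{document}
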